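\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\FN}{F_N}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\Red}{\mathrm{Red}}
\newcommand{\cvn}{\mathrm{cv}_N}
\newcommand{\cvnbar}{\overline{\mathrm{cv}}_N}
\newcommand{\CVNbar}{\overline{\mathrm{CV}}_N}
\newcommand{\CA}{{\cal A}}
\newcommand{\CF}{{\cal F}}
\newcommand{\CM}{{\cal M}}
\newcommand{\dF}{d_{\cal F}}
\newcommand{\lF}{\ell_{\cal F}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\def\epsilon{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

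\title{Dual laminations, convex cocompactness \\ and hyperbolic extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}\label{sec:intro}

A finitely generated group of mapping classes of a closed hyperbolic
surface is {\em convex cocompact} if its orbits in Teichm\"uller space
are quasi-convex \cite{fm}. This happens if and only if the group
embeds quasi-isometrically into the curve complex \cite{kel,ha1}, and
if and only if the associated extension of the surface group is
word-hyperbolic \cite{fm,ha1}. Bestvina, Bromberg, Kent and Leininger
\cite{bbkl} have deduced from the Masur--Minsky distance formula that
it is enough to ask for the group to be undistorted and purely
pseudo-Anosov.

\smallskip

For a free group $\FN$ of rank $N \geq 3$, the part of the geodesic
laminations is played by the dual lamination $L^2(T)$ which Coulbois,
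Hilion and Lustig \cite{chl} attach to an $\R$-tree $T$. It detects the
currents that have length zero in $T$ \cite{kl2}, and the dual
laminations of the {\em arational} trees are the points at infinity of
the free factor complex $\CF$ \cite{br,ha2}. On the other hand, no
distance formula is known for $\Out(\FN)$, and the above equivalences
have been carried over only in part.

\smallskip

In this paper we use dual laminations, together with some ergodic
theory, in place of a distance formula. For a finitely generated
subgroup $\Gamma \subset \Out(\FN)$, with word length $|\cdot|_\Gamma$,
we compare the following three conditions.

\medskip

\noindent{\bf 1.} The group $\Gamma$ is {\em convex cocompact}: the
orbit map $\Gamma \to \CF$ is a quasi-isometric embedding. This
condition has been characterized through Morse and contraction
properties of the orbits in Outer space \cite{hh,dt3}. It forces
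$\Gamma$ to be {\em purely iwip}: no element of infinite order fixes
the conjugacy class of a proper free factor.

\medskip

\noindent{\bf 2.} (see \S\ref{sec:trees}) The group $\Gamma$ is {\em
undistorted in Outer space}. Let $\|w\|$ be the cyclically reduced
length of $w \in \FN$ in a fixed basis, and set
\[
d(\varphi,\psi) = \log \, \sup_{w \neq 1}
\frac{\|\psi^{-1}(w)\|}{\|\varphi^{-1}(w)\|}\, .
\]
This is the Lipschitz distance on an orbit in Outer space. The
condition asks for constants $c, C > 0$ such that $d(1,\gamma) \geq
c\,|\gamma|_\Gamma - C$ for all $\gamma \in \Gamma$. Neither
hyperbolicity of $\Gamma$ nor any convexity of its orbits is assumed.

\medskip

\noindent{\bf 3.} (see \S\ref{sec:groups}) The preimage $E_\Gamma$ of
$\Gamma$ in $\Aut(\FN)$, which is an extension of $\FN$ by $\Gamma$, is
word-hyperbolic. This forces $\Gamma$ to be {\em purely atoroidal}: no
element of infinite order fixes a non-trivial conjugacy class of $\FN$.

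\medskip

Dowdall and Taylor \cite{dt1}, extending \cite{bfh}, have shown that
{\bf 1} implies {\bf 3} for purely atoroidal groups. Neither {\bf 2}
nor {\bf 3} implies {\bf 1}, since both hold for the cyclic group
generated by a reducible atoroidal automorphism \cite{bri}. A converse
is obtained in \cite{dt2} under an additional uniform hypothesis on the
geometry of $E_\Gamma$, namely a bound on the widths of all elements of
proper free factors. Our first result says that reducible elements are
the only obstruction:

\begin{thm}\label{thm:groups}
Let $\Gamma$ be a finitely generated subgroup of $\Out(\FN)$.

\smallskip
\noindent (a) $\Gamma$ is convex cocompact if and only if it is purely
iwip and undistorted in Outer space.

\smallskip
\noindent (b) If $\Gamma$ is purely iwip, then $E_\Gamma$ is
word-hyperbolic if and only if $\Gamma$ is convex cocompact and purely
atoroidal.
\end{thm}

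This is a consequence of an estimate for paths in the whole group
$\Out(\FN)$. Let $S \subset \Out(\FN)$ be finite, and let $\rho : \N
\to \R$ tend to infinity. An {\em $(S,\rho)$-path} is a sequence $g_0,
\ldots, g_L$ with $g_i^{-1}g_{i+1} \in S$ and $d(g_i,g_j) \geq
\rho(j-i)$ for all $i < j$. For example, the geodesics of any finitely
generated subgroup are $(S,\rho)$-paths, for suitable $S$ and $\rho$.

The {\em volume} $\vol(A)$ of a free factor $A$ is the number of edges
of its core graph with respect to the fixed basis. Given a function
$\tau : \N \to \N$, we say that a time $i$ is {\em $\tau$-reducible} if
there are a proper free factor $A$, an integer $V$ and a time $j > i +
\tau(V)$ such that $g_i^{-1}A$ and $g_j^{-1}A$ both have volume at most
$V$. We denote by $\dF$ the distance in $\CF$, and by $o \in \CF$ a
base vertex.

\begin{thm}\label{thm:paths}
Let $S$, $\rho$ and $\tau$ be as above, and let $\kappa = \max_{s \in
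S} d(1,s)$. For every $\epsilon > 0$ there is a constant $C$ such that
every $(S,\rho)$-path $g_0, \ldots, g_L$ satisfies
\[
d(g_0,g_L) \, \leq \, C \, \dF(g_0 o, g_L o) + \kappa \, n_\tau +
\epsilon L + C \, ,
\]
where $n_\tau$ is the number of its $\tau$-reducible times.
\end{thm}

In particular, a quasi-geodesic in the thick part of Outer space
projects to a quasi-geodesic of $\CF$ if and only if no free factor has
bounded volume at two very distant times
(Corollary~\ref{cor:quasi}). The same method applies to {\em all}
hyperbolic extensions, with or without reducible elements:

\begin{thm}\label{thm:extensions}
Assume that $E_\Gamma$ is word-hyperbolic. Then the vertices of $\CF$
with infinite stabilizer in $\Gamma$ form finitely many
$\Gamma$-orbits, and these stabilizers are quasi-convex in $\Gamma$.

Let $\hat d$ be the word metric on $\Gamma$ obtained by adding to a
finite generating set the stabilizer of one vertex from each of these
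orbits. Then for every $\epsilon > 0$ there is a constant $C$ such that
for all $\gamma \in \Gamma$:
\[
C^{-1} \dF(o,\gamma o) \, \leq \, \hat d(1,\gamma) \, \leq \,
C \, \dF(o,\gamma o) + \epsilon \, |\gamma|_\Gamma + C \, .
\]
\end{thm}

The proofs have two steps. The first (Proposition~\ref{prop:drift}) is
an analogue, for stationary sequences of automorphisms, of the fact
that iwip automorphisms act loxodromically on $\CF$ \cite{bf}: an
irreducible ergodic sequence with exponential growth moves through
$\CF$ with positive speed. To each end of such a sequence we associate
the dual lamination of an arational tree, and the main point is that
these two laminations are different. The second step
(Proposition~\ref{prop:nocancel}) shows that this progress cannot
cancel out along an $(S,\rho)$-path.

\smallskip

The growth of stationary products of mapping classes and of free group
automorphisms has been studied by Karlsson \cite{ka} and Horbez
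\cite{ho2}. We borrow the construction of invariant measures with
maximal exponent from the theory of matrix products \cite{fk}, and the
way in which reducing factors are played against a finite measure from
\cite{ho1}.

\medskip

\noindent{\em Aside:} Condition {\bf 2} implies that $\Gamma$ is
undistorted for the word metric of $\Out(\FN)$, which is the literal
analogue of the hypothesis of \cite{bbkl}. We do not know whether this
weaker assumption suffices in Theorem~\ref{thm:groups}~(a), nor whether
the term $\epsilon |\gamma|_\Gamma$ can be removed from
Theorem~\ref{thm:extensions}.

\section{$\R$-trees, currents and free factors}\label{sec:trees}

This section collects the known results on which the paper relies.

\smallskip

We denote by $\cvnbar = \cvn \cup \partial\cvn$ the space of minimal
very small $\FN$-actions on $\R$-trees, and by $\CVNbar$ its compact
projectivization. We let $\Out(\FN)$ act on the left, by
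$\|w\|_{\varphi T} = \|\varphi^{-1}(w)\|_T$. The {\em dual lamination}
$L^2(T) \subset \partial^2\FN$ is the intersection, over all $\epsilon
> 0$, of the closures of the sets of axes $(w^{-\infty},w^{+\infty})$
with $\|w\|_T < \epsilon$, see \cite{chl}.

A {\em current} is an $\FN$-invariant and flip-invariant Radon measure
on $\partial^2\FN$. Every $w \neq 1$ defines a counting current
$\eta_w$. By \cite{kl1} there is a continuous $\Out(\FN)$-invariant
pairing $\langle T,\mu \rangle$, homogeneous in $T \in \cvnbar$ and
linear in the current $\mu$, with $\langle T,\eta_w \rangle =
\|w\|_T$. By \cite{kl2} one has:
\begin{equation}\label{eq:dual}
\langle T,\mu \rangle = 0 \quad \Longleftrightarrow \quad
\Supp(\mu) \subset L^2(T)\, .
\end{equation}

Let $T_0$ be the Cayley tree of our fixed basis $\CA$, and write $|\mu|
= \langle T_0,\mu \rangle$. For an oriented segment $J$ of a tree
$\varphi T_0$ we denote by $\Cyl(J) \subset \partial^2\FN$ the set of
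lines that run through $J$. The number $|\varphi^{-1}\mu| = \langle
\varphi T_0,\mu \rangle$ is the sum of the $\mu(\Cyl(e))$, with one edge
$e$ from each $\FN$-orbit. In particular:
\begin{equation}\label{eq:edge}
\mu(\Cyl(e)) \leq |\varphi^{-1}\mu| \quad \mbox{for every edge $e$ of
$\varphi T_0$.}
\end{equation}
Let $\CM$ be the closure of the set of all $\eta_w/\|w\|$ with $w$
primitive. It is compact, and $\Out(\FN)$ acts on it by $\varphi \cdot
\mu = \varphi\mu/|\varphi\mu|$.

\smallskip

The function $d$ is non-negative and left-invariant, and it satisfies
the triangle inequality. For each constant $D$ only finitely many
$\varphi$ satisfy $d(1,\varphi) \leq D$. The supremum which defines
$d(1,\varphi)$ is attained at a primitive word of length at most $2$
\cite{frm}, so that
\begin{equation}\label{eq:max}
d(1,\varphi) = \max_{\mu \in \CM} \, \log |\varphi^{-1}\mu| \, .
\end{equation}

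\begin{rem}\label{rem:limit}
If a sequence $\varphi_k$ leaves every finite subset of $\Out(\FN)$,
then $d(1,\varphi_k) \to \infty$, and a subsequence of
$e^{-d(1,\varphi_k)} \varphi_k T_0$ converges to a tree $T \in
\partial\cvn$. We call $T$ a {\em limit tree} of the $\varphi_k$. If
$\mu_k \to \mu$, then along this subsequence one has
\[
\langle T,\mu \rangle = \lim \, e^{-d(1,\varphi_k)} \,
|\varphi_k^{-1}\mu_k| \, .
\]
\end{rem}

The vertices of the free factor complex $\CF$ are the conjugacy classes
of non-trivial proper free factors, and its edges are given by
inclusion. We only use its $1$-skeleton, which is Gromov hyperbolic
\cite{bf}, and we take $o = \langle a \rangle$ for some $a \in \CA$. By
\cite{hm,ab} and \cite{bf} there is a constant $B$ such that
\begin{equation}\label{eq:lip}
d(\psi,\varphi) \leq B \, d(\varphi,\psi) + B
\quad \mbox{and} \quad
\dF(\varphi o,\psi o) \leq B \, d(\varphi,\psi) + B \, .
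\end{equation}

We write $(y|z)_v$ for the Gromov product on $\CF \cup \partial\CF$, and
we fix $\delta > 0$ large enough for the following standard facts to
hold. One has $(y|z)_v \geq \min\{(y|u)_v,(u|z)_v\} - \delta$. If $y_n
\to y$ and $z_n \to z$, then $\limsup\, (y_n|z_n)_v \leq (y|z)_v +
\delta$. The distance from $v$ to a geodesic $[y,z]$ is at most $(y|z)_v
+ \delta$. Nearest point projection to a geodesic increases distances
by at most $\delta$.

\smallskip

A tree $T \in \partial\cvn$ is {\em arational} if no proper free factor
fixes a point of $T$ or acts with dense orbits on a subtree.

\begin{thm}\label{thm:known}
(a) {\rm (\cite{br,ha2})} Every arational tree $T$ determines a point
$\xi(T) \in \partial\CF$, and $\xi(T) = \xi(T')$ if and only if $L^2(T)
= L^2(T')$. Assume that $\varphi_k T_0$ converges projectively to $T \in
\partial\cvn$. If $T$ is arational, then $\varphi_k o$ converges to
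$\xi(T)$. Otherwise $\varphi_k o$ does not converge to a point of
$\partial\CF$.

\smallskip
\noindent (b) {\rm (\cite{br}, \S4)} Let $T$ be arational, $T' \in
\cvnbar$ and $\mu \in \CM$. If $\langle T,\mu \rangle = \langle T',\mu
\rangle = 0$, then $T'$ is arational and $L^2(T') = L^2(T)$.

\smallskip
\noindent (c) {\rm (\cite{chr}, \cite{br}, \S4)} If $T$ is arational,
then $L^2(T)$ is the union of a unique uncountable minimal lamination
and of at most countably many further leaves.

\smallskip
\noindent (d) {\rm (\cite{re}, see also \cite{ho1,ghl})} There is an
$\Out(\FN)$-equivariant Borel map which associates to the projective
class of every non-arational $T \in \partial\cvn$ a finite non-empty
set $\Red(T)$ of vertices of $\CF$.
\end{thm}

\section{A finiteness property at infinity}\label{sec:finite}

The action of $\Out(\FN)$ on $\CF$ is far from proper. We show here
that properness is recovered if one also keeps track of one direction
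at infinity. The argument is in the spirit of \cite{kl3}.

For a subset $K \subset \partial\CF$ and $r \geq 0$, let $W_r(K)$ be the
set of vertices $A$ of $\CF$ such that $(A|\xi)_o \geq r$ for some $\xi
\in K$.

\begin{lem}\label{lem:finite}
For every compact $K \subset \partial\CF$ and every $D \geq 0$ there
is $r \geq 0$ such that the following set is finite:
\[
H_r = \{ h \in \Out(\FN) \mid \dF(o,ho) \leq D, \;\;
hW_r(K) \cap W_r(K) \neq \emptyset \}
\]
\end{lem}

\begin{proof}
Otherwise there are pairwise distinct $h_k \in H_k$, and vertices $A_k$
such that $A_k$ and $h_kA_k$ lie in $W_k(K)$. As $K$ is compact, we may
assume that both sequences $A_k$ and $h_kA_k$ converge to points of
$\partial\CF$. We pass to further subsequences whenever needed.

Choose $\varphi_k \in \Out(\FN)$ such that the conjugacy class $a_k =
\varphi_k(a)$ is carried by $A_k$, and let $\mu \in \CM$ be the limit of
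$\mu_k = \eta_{a_k}/\|a_k\|$. The vertex $\varphi_k o$ is at distance at
most $1$ from $A_k$, so that a limit tree $U$ of the $\varphi_k$ is
arational, by Theorem~\ref{thm:known}~(a). Since
$|\varphi_k^{-1}\mu_k| \leq 1$, Remark~\ref{rem:limit} gives $\langle
U,\mu \rangle = 0$.

Now let $T$ be a limit tree of the $h_k^{-1}$. It is not arational,
because $h_k^{-1}o$ stays bounded. Hence $\langle T,\mu \rangle > 0$, by
Theorem~\ref{thm:known}~(b), and Remark~\ref{rem:limit} shows that
\[
\frac{\|h_k(a_k)\|}{\|a_k\|} = |h_k\mu_k| \longrightarrow \infty \, .
\]
The same argument applies to $h_k^{-1}$, $h_kA_k$ and $h_k\varphi_k$ in
place of $h_k$, $A_k$ and $\varphi_k$. It shows that along a subsequence
the inverse ratio tends to infinity as well, which is absurd.
\end{proof}

\section{Bounded cancellation along a contracted lamination}
\label{sec:cancel}

Fix a finite set $S \subset \Out(\FN)$, and let $X = S^\Z$, with the
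shift map $\sigma$. Every $x = (x_n) \in X$ defines a biinfinite
sequence $g_n = g_n(x)$ by
\[
g_0 = 1, \qquad g_{n+1} = g_n x_n \, ,
\]
so that $g_j(\sigma^n x) = g_n^{-1}g_{n+j}$. We write $T_n = g_nT_0$.
All measures on $X$, and on the extensions of $X$ considered below, are
Borel probability measures.

The shift lifts to the homeomorphism $\hat\sigma(x,\mu) = (\sigma x,
x_0^{-1}\cdot\mu)$ of $X \times \CM$. The Birkhoff sums of the
continuous function $f(x,\mu) = \log|x_0^{-1}\mu|$ are the numbers
$\log|g_n^{-1}\mu|$. Hence, if $\hat m$ is an ergodic
$\hat\sigma$-invariant measure, then for $\hat m$-almost every $(x,\mu)$
one has
\begin{equation}\label{eq:birkhoff}
\lim_{n \to \pm\infty} \, \frac{1}{n} \log |g_n^{-1}\mu| \, = \,
\int f \, d\hat m \, .
\end{equation}
We call this number the {\em exponent} of $\hat m$.

A lamination may carry many currents, and the ratio of the lengths of
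two of them in $T_n$ can a priori be arbitrary. The next proposition
says that, if one current is contracted, then no current on its support
is exponentially expanded.

\begin{prop}\label{prop:contracted}
Let $\hat m$ be ergodic, with negative exponent. Then for $\hat
m$-almost every $(x,\mu)$, every current $\nu \neq 0$ with $\Supp(\nu)
\subset \Supp(\mu)$ satisfies
\[
\limsup_{n \to +\infty} \, \frac{1}{n} \log |g_n^{-1}\nu| \, \leq \, 0 \, .
\]
\end{prop}

\begin{proof}
There are $\FN$-equivariant quasi-isometries $T_j \to T_{j+1}$ whose
constants depend only on $S$. A line $l \in \partial^2\FN$ is realized
by a geodesic $l_j \subset T_j$, and we can choose homeomorphisms $l_j
\to l_{j+1}$ which are uniformly bi-Lipschitz and uniformly close to
these quasi-isometries. We use them to identify all $l_j$ with one
another, and we write $|I|_j$ for the length in $T_j$ of a segment $I$
of $l$. By bounded cancellation \cite{coo} there is an integer $C \geq
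2$, depending only on $S$, such that:

\smallskip
\noindent (i) $C^{-1}|I|_j \leq |I|_{j+1} \leq C\,|I|_j$.

\smallskip
\noindent (ii) If a line runs through $I \subset l_j$ in $T_j$, then in
$T_{j+1}$ it runs through the segment obtained from $I \subset l_{j+1}$
by chopping off a piece of length $C$ at either end. (This segment is
empty if $|I|_{j+1} \leq 2C$.)

\smallskip

Starting with a segment $J_k \subset l_k$, the operation in (ii)
produces a nested sequence $J_k \supset J_{k+1} \supset \ldots$ of
segments of $l$, with $J_j \subset l_j$. We first show that this
sequence terminates if $l \in \Supp(\mu)$. Indeed, if $J_{j+1}$ is not
empty, then $|J_j|_j > 2$, so that $J_j$ contains an edge $e$ of $T_j$.
By (ii) we have $\Cyl(J_k) \subset \Cyl(e)$, and (\ref{eq:edge}) gives
\[
0 < \mu(\Cyl(J_k)) \leq |g_j^{-1}\mu| \, .
\]
For an integer $r \geq 1$, let $t_r(x,\mu)$ be the least $t \geq 0$ such
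that $|g_t^{-1}\mu|$ is smaller than each of the finitely many positive
values $\mu(\Cyl(J))$, where $J$ is an edge path of $T_0$ of length at
most $r$. This function is measurable, and by (\ref{eq:birkhoff}) it is
almost everywhere finite. We have shown:
\begin{equation}\label{eq:die}
\mbox{if $|J_k|_k \leq r-2$ and $t_r(\hat\sigma^k(x,\mu)) < D$, then
$J_{k+D} = \emptyset$.}
\end{equation}

Now fix $\epsilon > 0$. Choose an integer $R$ with
\begin{equation}\label{eq:R}
2C \sum_{i > R} e^{-\epsilon i} \leq 1 \, .
\end{equation}
Choose next an integer $u$ so large that $R$ iterations of the map $y
\mapsto y/C - C$, started at $u$, give a positive number, and set $r =
2u+3$. Finally choose $D > R$ such that $\hat m\{t_r \geq D\} <
\epsilon$.

Let $n$ be a large integer. We call $k \in \{0,\ldots,n-1\}$ {\em good}
if $k + D \leq n$ and $t_r(\hat\sigma^k(x,\mu)) < D$, and we denote by
$b(k)$ the number of integers in $[k,n-1]$ which are not good. By
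Birkhoff's theorem, almost surely $b(0) \leq \epsilon n$ for all large
$n$. For a leaf $l \in \Supp(\mu)$ and $0 \leq k \leq n$ we set
\[
Z(k) = \sup \, \{ \, |I|_n \mid I \subset l, \; |I|_k \leq 1 \} \, .
\]
Then $Z(n) = 1$, and (i) gives $Z(k) \leq C\,Z(k+1)$.

If $k$ is good, there is a better estimate. Let $|I|_k \leq 1$, and let
$J_k$ be the $u$-neighborhood of $I$ in $l_k$. By the choice of $u$ we
have $I \subset J_{k+R}$, whereas $J_{k+D}$ is empty by (\ref{eq:die}).
Thus $I$ is covered by the sets $J_{k+i-1} \smallsetminus J_{k+i}$ with
$R < i \leq D$, and the $i$-th of these is covered by $2C$ segments of
length at most $1$ in $T_{k+i}$. Therefore
\[
Z(k) \leq 2C \sum_{i=R+1}^{D} Z(k+i) \, .
\]
Using (\ref{eq:R}), we obtain by downward induction on $k$ that $Z(k)
\leq e^{\epsilon(n-k)} C^{b(k)}$. In particular, for large $n$ we have
$Z(0) \leq (eC)^{\epsilon n}$, for all leaves of $\Supp(\mu)$ at once.

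\smallskip

It remains to pass from leaves to currents. If $\nu$ is ergodic, with
$|\nu| = 1$ and $\Supp(\nu) \subset \Supp(\mu)$, then by Birkhoff's
theorem $\nu$ is a limit of currents $\eta_w/\|w\|$. Here $\|w\| \to
\infty$, and $w$ is a subword of a leaf, followed by at most one letter
which makes it cyclically reduced. Such a word satisfies $\|w\|_{T_n}
\leq (eC)^{\epsilon n}\|w\| + c_n$, where $c_n$ does not depend on $w$.
Hence
\[
|g_n^{-1}\nu| \leq (eC)^{\epsilon n} \, |\nu| \, .
\]
Both sides are linear and continuous in $\nu$, so that this inequality
holds for all currents supported in $\Supp(\mu)$. We conclude by
letting $\epsilon$ tend to $0$ along a sequence.
\end{proof}

\section{The dual laminations associated to a stationary sequence}
\label{sec:stationary}

Let $m$ be a shift-invariant measure on $X$. By Kingman's subadditive
ergodic theorem the two {\em drifts}
\[
\ell(x) = \lim_{n \to +\infty} \frac{d(1,g_n)}{n}
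\qquad \mbox{and} \qquad
\lF(x) = \lim_{n \to +\infty} \frac{\dF(o,g_no)}{n}
\]
exist almost everywhere.

\begin{defn}\label{def:reducible}
A sequence $x \in X$ is {\em reducible} if there are a proper free
factor $A$ and an integer $V$ such that $\vol(g_n^{-1}A) \leq V$ for
infinitely many $n > 0$. Otherwise $x$ is {\em irreducible}.
\end{defn}

The reducible sequences form a shift-invariant Borel set. Only finitely
many vertices of $\CF$ have volume at most $V$. Hence for a reducible
$x$ the sequence $g_no$ returns infinitely often to a bounded set, so
that $\lF(x) = 0$. By (\ref{eq:lip}) we also have $\lF(x) = 0$ if
$\ell(x) = 0$. Almost surely these are the only two ways in which $\lF$
can vanish:

\begin{prop}\label{prop:drift}
Let $m$ be a shift-invariant measure on $X$. For $m$-almost every
irreducible $x$ with $\ell(x) > 0$ the following holds:

\smallskip
\noindent (a) The limits $\xi^\pm(x) = \lim_{n \to \pm\infty} g_no$
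exist in $\partial\CF$.

\smallskip
\noindent (b) $\xi^+(x) \neq \xi^-(x)$.

\smallskip
\noindent (c) $\lF(x) > 0$.
\end{prop}

\begin{proof}
By ergodic decomposition we may assume that $m$ is ergodic, that almost
every $x$ is irreducible, and that $\ell$ is a positive constant.
Lemma~\ref{lem:lifts} below provides two ergodic measures $\hat m^+$ and
$\hat m^-$ on $X \times \CM$ which project to $m$, the first with
negative and the second with positive exponent. By (\ref{eq:birkhoff}),
for $\hat m^\pm$-almost every $(x,\mu)$ the length $|g_n^{-1}\mu|$ tends
to $0$ as $n \to \pm\infty$.

\smallskip
\noindent (a) Consider the compact space
\[
Y = \{ (x,\mu,[T]) \in X \times \CM \times \CVNbar \mid
\langle T,\mu \rangle = 0 \} \, ,
\]
with the homeomorphism $(x,\mu,[T]) \mapsto (\sigma x,
x_0^{-1}\cdot\mu, [x_0^{-1}T])$. For $\hat m^+$-almost every $(x,\mu)$
the sequence $(g_n)_{n \geq 0}$ leaves every finite set, and by
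Remark~\ref{rem:limit} each of its limit trees $T$ satisfies $\langle
T,\mu \rangle = 0$. Hence the image of $Y$ in $X \times \CM$ has full
$\hat m^+$-measure. Lifting $\hat m^+$ to $Y$ and averaging, we obtain
an invariant measure on $Y$ which projects to $\hat m^+$.

We claim that for this measure the tree $T$ is almost surely arational.
If not, there is a vertex $A_0$ of $\CF$ such that the set $Y_0$ of all
points with $T$ non-arational and $A_0 \in \Red(T)$ has positive
measure. By Poincar\'e recurrence, almost every point of $Y_0$
satisfies $A_0 \in \Red(g_n^{-1}T)$, that is $g_nA_0 \in \Red(T)$, for
infinitely many $n > 0$. As $\Red(T)$ is finite, it contains a factor
$A$ with $g_n^{-1}A = A_0$ for infinitely many $n > 0$. So the
reducible sequences have positive $m$-measure, contrary to our
assumption.

Thus for $\hat m^+$-almost every $(x,\mu)$ there is an arational tree
$T^+$ with $\langle T^+,\mu \rangle = 0$. By
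Theorem~\ref{thm:known}~(b), every limit tree of $(g_n)_{n \geq 0}$ is
arational and has the same dual lamination as $T^+$. This lamination
therefore depends only on $x$, and we denote it by $L^2_+(x)$. By
Theorem~\ref{thm:known}~(a) the sequence $g_no$ converges to $\xi^+(x) =
\xi(T^+)$ as $n \to +\infty$. In the same way $\hat m^-$ gives an
arational dual lamination $L^2_-(x)$ and the limit $\xi^-(x)$. By
(\ref{eq:dual}), for $\hat m^\pm$-almost every $(x,\mu)$ we have
$\Supp(\mu) \subset L^2_\pm(x)$.

\smallskip
\noindent (b) For almost every $x$ we can choose $\mu^+$ and $\mu^-$ in
$\CM$ such that $(x,\mu^\pm)$ has all of the $\hat m^\pm$-almost sure
properties obtained so far, including for $\mu^+$ the conclusion of
Proposition~\ref{prop:contracted}. Since $\inf_n |g_n^{-1}\mu^\pm| = 0$,
it follows from (\ref{eq:edge}) that these currents have no atoms. By
Theorem~\ref{thm:known}~(c), the support of $\mu^\pm$ is then equal to
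the uncountable minimal sublamination of $L^2_\pm(x)$.

If $\xi^+(x) = \xi^-(x)$, then $L^2_+(x) = L^2_-(x)$, and hence
$\Supp(\mu^-) = \Supp(\mu^+)$. But $|g_n^{-1}\mu^-|$ grows exponentially
as $n \to +\infty$. This contradicts Proposition~\ref{prop:contracted}.

\smallskip
\noindent (c) The maps $\xi^\pm$ are measurable, and $\partial\CF$ is a
Polish space. Hence there are a compact set $K \subset \partial\CF$ and
a constant $D$ such that the set $G$ of all $x$ with
\[
\xi^+(x) \in K, \quad (\xi^+(x)|\xi^-(x))_o \leq D, \quad
d(1,g_j) \geq \ell j/2 - D \;\mbox{ for all } j \geq 0
\]
has positive measure. For almost every $x$ the set $E = \{n \geq 0 \mid
\sigma^nx \in G\}$ has positive density. Let $(y_p)_{p \in \Z}$ be a
quasi-geodesic from $\xi^-(x)$ to $\xi^+(x)$, with constants depending
only on $\delta$. Since $\xi^\pm(\sigma^nx) = g_n^{-1}\xi^\pm(x)$, there
is a constant $D_1$ such that for each $n \in E$ we can choose $p(n)
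\in \Z$ with $\dF(g_no,y_{p(n)}) \leq D_1$.

Let $r$ and the finite set $H_r$ be given by Lemma~\ref{lem:finite}, for
$K$ and $2D_1$. Assume that $n < n'$ lie in $E$ and that $p(n) =
p(n')$. Then $h = g_n^{-1}g_{n'}$ moves $o$ by at most $2D_1$, and it
maps $\xi^+(\sigma^{n'}x) \in K$ to $\xi^+(\sigma^nx) \in K$. Any vertex
close enough to $\xi^+(\sigma^{n'}x)$ lies in $W_r(K)$, and so does its
$h$-image. Hence $h \in H_r$. As $d(1,h) \geq \ell\,(n'-n)/2 - D$, this
bounds $n'-n$.

The fibers of the map $p : E \to \Z$ are thus of bounded cardinality.
It follows that $\max_{0 \leq i \leq n} \dF(o,g_io)$ grows at least
linearly with $n$, and so $\lF(x) > 0$.
\end{proof}

The lemma used above is a variant of a classical argument, compare
\cite{fk}.

\begin{lem}\label{lem:lifts}
If $m$ is ergodic and $\ell > 0$, then $m$ is the projection of an
ergodic measure on $X \times \CM$ with positive exponent, and also of
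one with negative exponent.
\end{lem}

\begin{proof}
By (\ref{eq:max}) there is $\mu_n(x) \in \CM$, depending only on $x_0,
\ldots, x_{n-1}$, with $\log|g_n^{-1}\mu_n(x)| = d(1,g_n)$. Let $m_n$ be
the image of $m$ under $x \mapsto (x,\mu_n(x))$. The measure $\frac1n
\sum_{i=0}^{n-1} \hat\sigma^i_* m_n$ projects to $m$, and the integral
of $f$ with respect to it equals $\frac1n \int d(1,g_n)\,dm$. A weak
limit of these measures is invariant, projects to $m$, and gives $f$
the integral $\ell$. Almost all of its ergodic components project to
$m$, and a set of positive measure of them have positive exponent.

The distribution of $d(1,g_{-n})$ is that of $d(g_n,1)$. Hence
(\ref{eq:lip}) shows that $\frac1n \int d(1,g_{-n})\,dm$ has a positive
limit too. The same construction, applied to $\hat\sigma^{-1}$ and to
the function $\log|g_{-1}^{-1}\mu| = -f(\hat\sigma^{-1}(x,\mu))$, gives
a measure with negative exponent.
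\end{proof}

\section{Long paths in the free factor complex}\label{sec:paths}

Every path $g_0, \ldots, g_L$ with steps in $S$ defines a point $x \in
X$ of period $L$, by $x_i = g_i^{-1}g_{i+1}$ for $0 \leq i < L$. We call
the average of the Dirac measures at $x, \sigma x, \ldots,
\sigma^{L-1}x$ the {\em empirical measure} of the path. It is
shift-invariant.

\begin{rem}\label{rem:subadd}
Consider a sequence of paths whose lengths $L$ tend to infinity and
whose empirical measures converge weakly to $m$. Cut each path into
blocks of length $R$, and average the triangle inequality over the $R$
ways of placing the cuts. This gives $\limsup d(g_0,g_L)/L \leq
\frac1R \int d(1,g_R)\,dm$ for every $R$, and hence
\[
\limsup \, \frac{d(g_0,g_L)}{L} \, \leq \, \int \ell \, dm \, .
\]
The same holds for any left-invariant metric on the group generated by
$S$, with the corresponding drift in place of $\ell$.
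\end{rem}

A lower bound of this kind is not automatic, since the measure $m$ does
not see whether distant parts of a path undo each other. To rule this
out we use Lemma~\ref{lem:finite}, together with the following fact
about hyperbolic spaces, due to Olshanskii (\cite{ol}, see also
\cite{dgo}, \S3).

\begin{lem}\label{lem:polygon}
There is a constant $Q \geq 1$ with the following property. Divide the
sides of a geodesic $n$-gon in $\CF$ into two classes, of total lengths
$P_1$ and $P_2$, and assume that $P_1 \geq \max\{\alpha n, QP_2\}$ for
some $\alpha \geq Q$. Then two distinct sides of the first class
contain segments of length at least $\alpha/Q$ which are at Hausdorff
distance at most $Q$ from each other. \qed
\end{lem}

\begin{prop}\label{prop:nocancel}
Consider a sequence of $(S,\rho)$-paths $g_0,\ldots,g_L$ whose lengths
$L$ tend to infinity and whose empirical measures converge to $m$. If
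$\dF(g_0o,g_Lo)/L$ tends to $0$, then $m$-almost every $x$ is reducible
or satisfies $\ell(x) = 0$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:drift}~(c) it suffices to show that $\beta =
\int \lF \, dm$ vanishes. Assume that $\beta > 0$, and let $X_+ = \{\lF
> 0\}$. Almost every point of $X_+$ is irreducible and satisfies $\ell >
0$, so that Proposition~\ref{prop:drift} applies to it.

\medskip
\noindent {\em Choice of constants.} Set $b = \delta + \max_{s \in S}
\dF(o,so)$, and fix $\theta > 0$ such that
\begin{equation}\label{eq:theta}
3(Q+1)\,b\,\theta \leq \beta/4 \qquad \mbox{and} \qquad
4(b+Q)\,\theta < \beta/(9Q) \, .
\end{equation}
Choose a compact set $K \subset \partial\CF$ and a constant $D$ such
that
\[
G = \{ x \in X_+ \mid \xi^\pm(x) \in K, \;
(\xi^+(x)|\xi^-(x))_o \leq D \}
\]
satisfies $m(X_+ \smallsetminus G) < \theta^2$. Set $D' = D + 3\delta +
b + Q$. Let $r$ and the finite set $H_r = H_r^{-1}$ be given by
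Lemma~\ref{lem:finite}, for $K$ and $2D'$. Since $\rho$ tends to
infinity, there is an integer $M$ such that along every $(S,\rho)$-path
\begin{equation}\label{eq:M}
g_i^{-1}g_{i'} \in H_r \quad \Longrightarrow \quad |i-i'| \leq M \, .
\end{equation}
Finally let $R$ be an integer, which will be taken large with respect
to all of these data.

\medskip
\noindent {\em Regular blocks.} A {\em block} is a path $g_j, \ldots,
g_{j+R}$ with steps in $S$. We say that a time $i$ of this block is {\em
good} if $j + M < i < j + R - M$, if $(g_jo\,|\,g_{j+R}o)_{g_io} \leq D
+ 2\delta$, and if both $g_i^{-1}g_jo$ and $g_i^{-1}g_{j+R}o$ lie in
$W_{r+\delta}(K)$. The other times are {\em bad}. The block is {\em
regular} if it has at most $\theta R$ bad times. Let $X_{\rm reg}$ be
the set of $x \in X$ for which $g_0, \ldots, g_R$ is regular. This
condition only involves $x_0, \ldots, x_{R-1}$.

For every $x \in G$ there is a least integer $n(x) \geq 0$ such that,
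for all $j, j' \geq n(x)$, the vertices $g_{-j}o$ and $g_{j'}o$ lie in
$W_{r+\delta}(K)$ and have Gromov product at most $D + 2\delta$ at $o$.
Choose $n_0 > M$ such that $G_0 = \{x \in G \mid n(x) \leq n_0\}$ still
satisfies $m(X_+ \smallsetminus G_0) < \theta^2$. A time $i \in
[n_0,R-n_0]$ of the block $g_0, \ldots, g_R$ is good whenever
$\sigma^ix \in G_0$. As $X_+$ is shift-invariant, the integral over
$X_+$ of the number of bad times is at most $\theta^2(R+1) + 2n_0 \leq
2\theta^2R$, for large $R$. Hence $m(X_+ \smallsetminus X_{\rm reg})
\leq 2\theta$.

The function $\dF(o,g_Ro)/R$ is bounded by $b$, and it tends to $0$
almost everywhere outside $X_+$. For large $R$ its integral over $X
\smallsetminus X_{\rm reg}$ is therefore at most $3b\theta$. Its
integral over $X$ is at least $\beta$, by subadditivity. Let $F$ be the
continuous function which equals $\dF(o,g_Ro)$ on $X_{\rm reg}$ and
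$-Q\,\dF(o,g_Ro)$ elsewhere. We obtain from (\ref{eq:theta}):
\begin{equation}\label{eq:F}
\int F \, dm \, \geq \, \tfrac34 \, \beta R \, .
\end{equation}
We now fix $R$, so large that in addition
\begin{equation}\label{eq:Rlarge}
\beta R/3 \geq Q \qquad \mbox{and} \qquad
\beta R/(9Q) \geq r + \delta + D' + 3Q + 1 \, .
\end{equation}

\medskip
\noindent {\em Two blocks which travel together.} Consider a path far
out in the given sequence. There are $R$ ways to cut it into
consecutive blocks and two end pieces of length less than $R$. By
(\ref{eq:F}), for one of them the sum of the values of $F$ on the
blocks is at least $\frac23\beta L$.

Join the images in $\CF$ of consecutive cut points by geodesics, and
close up by $[g_0o,g_Lo]$. This gives a polygon with $n \leq L/R + 3$
sides. We put the sides which come from regular blocks into the first
class, and all others into the second. The two end pieces and the
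closing side have total length $o(L)$. Hence, for large $L$, we have
$P_1 - QP_2 \geq \beta L/2$, and Lemma~\ref{lem:polygon} applies with
$\alpha = \beta R/3$. It provides two distinct regular blocks whose
sides $p$ and $p'$ contain segments $q$ and $q'$ of length at least
$\beta R/(3Q)$, at Hausdorff distance at most $Q$.

Project the vertices $g_io$ of each of these two blocks to the
corresponding side. Consecutive projections are at most $b$ apart, so
every point of the side is within $b$ of some projection. The points of
$q$ which lie within $b+Q$ of the projection of a bad time, of either
block, form a set of length at most $4(b+Q)\theta R$. By
(\ref{eq:theta}) there is a point $z$ outside this set in the middle
third of $q$. Choose $z' \in q'$ with $\dF(z,z') \leq Q$. Then $z$ is
within $b$ of the projection of a good time $i$ of the first block, and
$z'$ is within $b$ of the projection of a good time $i'$ of the second.
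At a good time the distance to the side is at most $D + 3\delta$. Hence
$g_io$ and $g_{i'}o$ are both within $D'$ of $z$ and of $z'$.

\medskip
\noindent {\em Conclusion.} Let $y$ be a vertex on $q$ with $\dF(y,z)
\geq \beta R/(9Q) - 1$. It lies between $z$ and an endpoint $v$ of $p$,
so that
\[
(y|v)_{g_io} \, \geq \, \dF(y,z) - D' \, .
\]
Choose $y' \in q'$ with $\dF(y,y') \leq Q$. It lies between $z'$ and an
endpoint $v'$ of $p'$, so that
\[
(y|v')_{g_{i'}o} \, \geq \, \dF(y',z') - Q - D' \, \geq \,
\dF(y,z) - 3Q - D' \, .
\]
By (\ref{eq:Rlarge}) both Gromov products are at least $r + \delta$. As
$i$ and $i'$ are good, the vertices $g_i^{-1}v$ and $g_{i'}^{-1}v'$ lie
in $W_{r+\delta}(K)$. It follows that $g_i^{-1}y$ and $g_{i'}^{-1}y$ lie
in $W_r(K)$. The element $h = g_i^{-1}g_{i'}$ maps the second of these
vertices to the first, and it moves $o$ by at most $2D'$. Thus $h \in
H_r$, and (\ref{eq:M}) gives $|i-i'| \leq M$. But good times of distinct
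blocks are more than $2M$ apart. This contradiction shows that $\beta =
0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
If the statement fails, then for every $k$ there is an $(S,\rho)$-path
with
\[
d(g_0,g_L) \, > \, k\,\dF(g_0o,g_Lo) + \kappa\,n_\tau + \epsilon L + k \, .
\]
Since $d(g_0,g_L) \leq \kappa L$, the lengths $L$ tend to infinity with
$k$, and $\dF(g_0o,g_Lo)/L$ tends to $0$. After passing to a
subsequence, the empirical measures converge to some $m$, and $n_\tau/L$
converges to some $t \in [0,1]$. Remark~\ref{rem:subadd} gives
\begin{equation}\label{eq:lower}
\int \ell \, dm \, \geq \, \kappa t + \epsilon \, .
\end{equation}

Let $X_J$ be the set of $x \in X$ for which the time $0$ is
$\tau$-reducible in the path $g_0(x), \ldots, g_J(x)$. It depends only
on $x_0, \ldots, x_{J-1}$, and so it is open and closed. Its empirical
measure is at most $(n_\tau + J)/L$, whence $m(X_J) \leq t$. The sets
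$X_J$ increase with $J$, and their union contains every reducible
sequence: one only has to enlarge the integer $V$ in
Definition~\ref{def:reducible} so that $\vol(A) \leq V$. Hence the
reducible sequences have measure at most $t$.

By Proposition~\ref{prop:nocancel} the drift $\ell$ vanishes at almost
every other point, and it is bounded by $\kappa$. Thus $\int \ell\,dm
\leq \kappa t$, which contradicts (\ref{eq:lower}).
\end{proof}

\begin{cor}\label{cor:quasi}
Let $(g_i)$ be a finite or infinite sequence in $\Out(\FN)$ which
satisfies, for some $\lambda \geq 1$ and all $i < j$,
\[
(j-i)/\lambda - \lambda \, \leq \, d(g_i,g_j) \, \leq \, \lambda\,(j-i) \, .
\]
If it has no $\tau$-reducible time, then $(g_io)$ is a quasi-geodesic
in $\CF$, with constants depending only on $N$, $\lambda$ and $\tau$.
Conversely, if $(g_io)$ is a quasi-geodesic, then there is no
$\tau$-reducible time, for a function $\tau$ which depends only on $N$
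and on the quasi-geodesic constants.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:paths} to all finite subpaths, with $S = \{s \mid
d(1,s) \leq \lambda\}$ and $\epsilon = 1/(2\lambda)$. For the converse,
a bound on $\vol(g_i^{-1}A)$ gives a bound on $\dF(g_io,A)$.
\end{proof}

Since $\Out(\FN)$ acts cocompactly on each thick part of Outer space,
every quasi-geodesic in a thick part is at bounded distance from a
sequence $(g_iT_0)$ as in the corollary.

\section{From paths to subgroups and their extensions}\label{sec:groups}

Let $\Gamma \subset \Out(\FN)$ be generated by a finite symmetric set
$S$. The geodesics of $\Gamma$ are $(S,\rho)$-paths for a suitable
$\rho$, because $d(1,\gamma)$ tends to infinity with $|\gamma|_\Gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:groups}~(a)]
A convex cocompact group is purely iwip, since its elements of infinite
order have unbounded orbits in $\CF$. It is undistorted in Outer space
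by (\ref{eq:lip}).

Conversely, let $\Gamma$ be purely iwip. As $\Out(\FN)$ is virtually
torsion-free, every vertex of $\CF$ has finite stabilizer in $\Gamma$.
Hence only finitely many elements of $\Gamma$ map some factor of volume
at most $V$ to a factor of volume at most $V$. Let $\tau(V)$ be a bound
for their word lengths. Then no geodesic of $\Gamma$ has a
$\tau$-reducible time, and Theorem~\ref{thm:paths} gives, for every
$\epsilon > 0$, a constant $C_\epsilon$ such that
\[
d(1,\gamma) \, \leq \, C_\epsilon\,\dF(o,\gamma o) +
\epsilon\,|\gamma|_\Gamma + C_\epsilon \qquad
\mbox{for all } \gamma \in \Gamma \, .
\]
If $d(1,\gamma) \geq c\,|\gamma|_\Gamma - C$, the choice $\epsilon =
c/2$ shows that $\Gamma$ is convex cocompact.
\end{proof}

Assume now that $E_\Gamma$ is word-hyperbolic. Then so is $\Gamma$
\cite{mo}, and the Cayley graph of $E_\Gamma$ satisfies the {\em
flaring condition} (\cite{ms}, \S5): there are $\lambda > 1$ and $M \geq
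1$ such that, for any two lifts to $E_\Gamma$ of a geodesic $g_{-M},
\ldots, g_M$ of $\Gamma$ which are far enough apart in the fiber over
$g_0$, their distance in the fiber over $g_{-M}$ or over $g_M$ is at
least $\lambda$ times larger. We apply this to a lift $(\Phi_i)$ and to
its translate $(w^j\Phi_i)$, for $1 \neq w \in \FN$. Dividing by $j$
and letting $j$ tend to infinity, we obtain:
\begin{equation}\label{eq:flare}
\lambda \, \|g_0^{-1}(w)\| \, \leq \,
\max \{ \|g_{-M}^{-1}(w)\|, \|g_M^{-1}(w)\| \} \, .
\end{equation}
Along a geodesic, once the length of $w$ has failed to decrease during
$M$ steps, it is therefore multiplied by at least $\lambda$ during each
subsequent period of $M$ steps. In particular, $\lambda$ can be made as
large as we please by increasing $M$.

\begin{proof}[Proof of Theorem~\ref{thm:groups}~(b)]
One implication is the main theorem of \cite{dt1}. For the other, let
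$E_\Gamma$ be word-hyperbolic. It does not contain $\Z^2$, so that
$\Gamma$ is purely atoroidal. Let $1 = g_0, \ldots, g_L = \gamma$ be a
geodesic, and let $a \in \CA$. Since $\|a\| = 1 \leq \|g_M^{-1}(a)\|$,
we deduce from (\ref{eq:flare}) that $\|g_{jM}^{-1}(a)\| \geq
\lambda^{j-1}$ whenever $jM \leq L$. Hence $\Gamma$ is undistorted in
Outer space, and part (a) applies.
\end{proof}

For groups with reducible elements we need that free factors flare in
the same way as conjugacy classes.

\begin{lem}\label{lem:volume}
If $E_\Gamma$ is word-hyperbolic, then there are constants $M$ and $V_0$
such that, for every geodesic $g_{-M}, \ldots, g_M$ of $\Gamma$ and every
proper free factor $A$ with $\vol(g_0^{-1}A) \geq V_0$, one has
\[
2\,\vol(g_0^{-1}A) \, \leq \,
\max\{\vol(g_{-M}^{-1}A), \vol(g_M^{-1}A)\} \, .
\]
\end{lem}

\begin{proof}
Choose $M$ such that (\ref{eq:flare}) holds with $\lambda = 12N$. This
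settles the case where $A$ is cyclic. In the other case let $T_i^A$ be
the minimal $A$-invariant subtree of $T_i = g_iT_0$, and set $V =
\vol(g_0^{-1}A)$. We may assume that $g_0 = 1$. In this proof,
``bounded'' means bounded in terms of $S$ and $M$ only.

The core graph of $A$ has at most $3N$ topological edges. Hence $T_0^A$
contains an edge path $J$ of length at least $V/(3N)$ with no branch
point in its interior. Apply (\ref{eq:flare}) to the word read along
$J$, made cyclically reduced by adding at most one letter. We find $i =
\pm M$ such that an equivariant quasi-isometry $T_0 \to T_i$, with
bounded constants, maps the endpoints of $J$ to those of a segment $J'$
whose length is at least $4V$, up to a bounded error.

The branch points of $T_0^A$ and of $T_i^A$ are the centers of the
ideal triangles with vertices in $\partial A$. So the quasi-isometry
matches these two subtrees, and also their sets of branch points, up to
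bounded distance. Hence, after chopping off a bounded piece at either
end, $J'$ is contained in $T_i^A$ and contains no branch point of it.
Such a segment embeds into the quotient $T_i^A/A$. Thus $4V -
\vol(g_i^{-1}A)$ is bounded above, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extensions}]
Let $\Gamma_A$ be the stabilizer of a vertex $A$ of $\CF$, and let $g_0,
\ldots, g_L$ be a geodesic with endpoints in $\Gamma_A$. The numbers
$V_i = \vol(g_i^{-1}A)$ equal $\vol(A)$ at both ends. By
Lemma~\ref{lem:volume}, their maximum is either smaller than the
threshold of that lemma, or it is attained within $M$ steps of an end.
So the $V_i$ are bounded in terms of $A$ alone. Hence all $g_i$ lie in a
fixed finite union of cosets $\Gamma_Ah$, and $\Gamma_A$ is
quasi-convex.

If $\Gamma_A$ is infinite, we can take $L$ arbitrarily large. Then the
volume at the midpoint is below the threshold of
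Lemma~\ref{lem:volume}, since otherwise it would at least double every
$M$ steps in one of the two directions. Thus the orbit of $A$ meets a
fixed finite set of vertices. This proves the first assertion.

\smallskip

Let $A_1, \ldots, A_k$ be the vertices whose stabilizers are used to
define $\hat d$. The elements of $S \cup \Gamma_{A_1} \cup \ldots \cup
\Gamma_{A_k}$ move $o$ by a bounded amount, which gives the left hand
inequality.

Assume that the right hand inequality fails for some $\epsilon > 0$.
Since $\hat d(1,\gamma) \leq |\gamma|_\Gamma$, there are then geodesics
$g_0, \ldots, g_L$ with $L \to \infty$, with $\dF(g_0o,g_Lo)/L \to 0$,
and with $\hat d(g_0,g_L) \geq \epsilon L$. We may assume that their
empirical measures converge to some $m$. For $m$-almost every $x$ the
sequence $(g_n(x))$ is a geodesic of $\Gamma$. We have seen in the
proof of Theorem~\ref{thm:groups}~(b) that $\Gamma$ is undistorted in
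Outer space, so that $\ell(x) > 0$. By
Proposition~\ref{prop:nocancel}, almost every $x$ is reducible.

For such an $x$ there are vertices $A$ and $A'$ with $g_n^{-1}A = A'$
for infinitely many $n > 0$. These $g_n$ are distinct and lie in one
left coset of $\Gamma_{A'}$. Hence $\Gamma_{A'}$ is infinite, and so it
is conjugate in $\Gamma$ to some $\Gamma_{A_j}$. It follows that $\hat
d(1,g_n)$ is bounded along these $n$. The drift of $\hat d$ thus
vanishes almost everywhere, and Remark~\ref{rem:subadd} gives $\hat
d(g_0,g_L)/L \to 0$, a contradiction.
\end{proof}

\begin{rem}
Theorems \ref{thm:groups} and \ref{thm:extensions} determine all convex
cocompact subgroups of a group $\Gamma$ with word-hyperbolic extension.
They are precisely the quasi-convex subgroups of $\Gamma$ which have
finite intersection with every conjugate of $\Gamma_{A_1}, \ldots,
\Gamma_{A_k}$.
\end{rem}

\end{document}
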